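# Counting triangulated manifolds by circuit ranks, and the sharp threshold for spanning 3- and 4-spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the sharp threshold for a spanning $d$-sphere in the Linial–Meshulam random complex for $d=3,4$, and the asymptotic minimum weight of a spanning $d$-sphere for $d=2,3,4$. The main step is a new bound on the number of triangulations. In particular, there are $m^{m/10+o(m)}$ simplicial closed 3-manifolds with at most $m$ tetrahedra. We represent a triangulation by two-dimensional maps and use their circuit ranks to measure its distance from a tree-like gluing.

## 1. Introduction

Give each $(d+1)$-subset $F$ of $[n]$ an independent uniform weight $\xi_F\in[0,1]$. The sets with $\xi_F\le p$ are the $d$-faces of the Linial–Meshulam complex $Y_d(n,p)$. A *spanning sphere* is a simplicial complex with vertex set $[n]$ that is homeomorphic to $S^d$. For which $p$ does $Y_d(n,p)$ contain one? What is the minimum total facet weight $W_{n,d}$ of one? For $d=1$ these are the Hamiltonicity and random travelling salesman problems.

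### Previous results

Luria and Tessler [LT] found the sharp threshold for $d=2$. To my knowledge, even its order was unknown for $d\ge3$. Lubetzky and Peled [LP] solved a related non-spanning problem for stacked triangulations.

Georgakopoulos, Haslegrave and Larsson Danielsson [GHL] determined $W_{n,2}$ up to a factor $e/2$ and proved $W_{n,d}=O(n^{1-1/d})$. Their lower bounds are $\Omega(n^{13/21})$ for $d=3$ and $\Omega(1)$ for $d=4$. Their method gives none for $d\ge5$.

The obstacle is the number of spheres with $m$ facets. Whether it is exponential, a question of Durhuus–Jónsson [DJ] and Gromov, is open [DP]. The known bounds have the form $C^m m^{\theta m}$.

- For simplicial 3-spheres the best exponent was $\theta=2/7$, due to Larsson Danielsson (see [GHL, §3]).
- For coloured, not necessarily simplicial, spheres, Chapuy and Perarnau [CP] obtained $\theta=\frac16+\frac{3(d-3)}{20}$, improving on Rivasseau [R]. They showed that $1/6$ is exact for coloured 3-manifolds, and remarked that the uncoloured case seems more involved.

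### New results

Put
$$\gamma_2=\frac{256}{27},\qquad \gamma_d=\frac{(d+1)^{d+1}}{d^d}\quad(d\ge3),\qquad p_d=\Big(\frac{e}{\gamma_d n}\Big)^{1/d}.$$

**Theorem A.** Fix $\varepsilon>0$. The following hold with probability tending to 1.

1. For every $d\ge2$, $Y_d(n,(1+\varepsilon)p_d)$ contains a spanning sphere, and $W_{n,d}\le(1+\varepsilon)\,dnp_d/e$.
2. For $d\in\{2,3,4\}$, $Y_d(n,(1-\varepsilon)p_d)$ contains no spanning sphere, and $W_{n,d}\ge(1-\varepsilon)\,dnp_d/e$.
3. For $d\ge5$, $Y_d(n,n^{-3/d-\varepsilon})$ contains no spanning sphere, and $W_{n,d}\ge n^{1-3/d-\varepsilon}$.

This settles both problems, with exact constants, in dimensions 3 and 4. For $d=2$, only the upper bound on $W_{n,2}$ is new, and it closes the gap in [GHL].

**Theorem B.** For $d\ge3$, let $T_d(m)$ be the number of isomorphism types of simplicial closed connected $d$-manifolds with at most $m$ facets.

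1. $T_d(m)\le C^m m^{\frac{d-2}{2d+4}m}$, and $T_d(m)\le m^{(3/d+o(1))m}$.
2. $T_3(m)=m^{m/10+o(m)}$.
3. For $d=3,4$, there are at most $C^m m^{m/10}$ simplicial $d$-spheres with $m$ facets.

For $d\ge5$ the bounds in Theorem A do not match, and I do not settle Gromov's question.

### Method

Bonzom, Lionni and Rivasseau [BLR] make an auxiliary choice, a pairing, which turns a coloured triangulation of any dimension into a superposition of two-dimensional maps. They then compare it with tree-like gluings through the circuit ranks of these maps.

Our construction for uncoloured complexes is similar, with an order on the vertices in place of the pairing. The resulting maps are planar. Their total circuit rank, minus that of a tree-like gluing, bounds the number of gluings that are expensive to describe.

Section 9 uses the pairing construction of [BLR] directly, to find the order of a growth exponent asked about in [CP].

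## 2. Conventions

The letter $C$ denotes constants depending only on $d$. Homology has coefficients in $\mathbb F_2$.

In the proofs, a *$d$-manifold* is a connected pure $d$-dimensional simplicial complex in which the link of each nonempty face $\sigma$ has the homology of $S^{d-|\sigma|}$. It is a *homology sphere* if it also has the homology of $S^d$. These classes contain all triangulated closed connected manifolds and spheres, respectively.

We write $n,E,m$ for the numbers of vertices, edges and facets. Faces with $d$, $d-1$ and $d-2$ vertices are called *ridges*, *hinges* and *pivots*. A *slot* is a facet together with one of its ridges. A *missing facet* is a non-face with $d+1$ vertices all of whose proper subsets are faces.

We use three standard facts.

**(F1)** The link of a hinge is a cycle, and the link of a pivot is a triangulated 2-sphere. The facets containing a given face are connected through ridges containing that face. Hence a manifold is determined by its *gluing data*: which slots are glued, and by which bijections.

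**(F2)** Euler's relations give $E=m+n$ for 3-manifolds and $2E=m+6n-12$ for homology 4-spheres. In both cases $m\le n^2$.

**(F3)** A homology sphere of dimension at least 2 with a missing facet is the connected sum, along that facet, of two homology spheres. This follows from Alexander duality and Mayer–Vietoris. So every homology sphere is a tree-like connected sum of *prime* ones, meaning ones with no missing facet.

A sphere is *stacked* if its prime summands are simplex boundaries. The *excess*
$$x=m-dn+(d+2)(d-1)$$
is additive under connected sum and vanishes on simplex boundaries.

## 3. Planar maps and circuit ranks

Let $d\ge3$. A set of ridges *generates* a manifold if all ridges can be obtained from it by repeating the following rule: when all but one of the ridges around a hinge are present, add the last.

The rule never joins different components of the dual graph. So a generating set contains a spanning tree of that graph and has at least $m-1$ elements. The next lemma is in the spirit of [DJ] and [B].

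**Lemma 1.** At most $C^m m^L$ types of $d$-manifolds with $m$ facets have a generating set of size at most $m-1+L$.

*Proof.* Choose a spanning tree inside the generating set. There are at most $C^m$ trees of $m$ simplices. To describe the other $\ell\le L$ generating ridges, mark their $2\ell$ slots, pair these slots, and give the gluing bijections. This has at most $C^m m^\ell$ outcomes.

For each remaining ridge, record at one of its slots the hinge used to add it and the number $t$ of facets around that hinge. Each hinge is used at most once, so the numbers $t$ sum to at most $\binom{d+1}2m$. These records therefore have at most $C^m$ outcomes.

To decode a record, walk around its hinge, away from the recorded slot, across $t-1$ known gluings. This finds the partner slot and the gluing bijection. The earliest undecoded record in the generating order can always be decoded, so trying all records repeatedly recovers the gluing data. ∎

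Now order the vertices of a manifold $M$. For a pivot $\sigma$, call a vertex of its link *early* if it precedes $\max\sigma$, and *late* otherwise. Let $H_\sigma$ be the plane graph induced in the link by the late vertices. Let $c_\sigma$ be the number of components induced by the early vertices.

Splitting off the first $d-2$ vertices of a face gives two bijections:

- ridges of $M$ correspond to edges of the maps $H_\sigma$;
- facets of $M$ correspond to triangles of the links with three late vertices.

The circuit rank $\operatorname{rk}$ of a graph is the number of edges outside a spanning forest. Define
$$L=\sum_\sigma\operatorname{rk}H_\sigma-(m-1).$$

**Lemma 2.** $M$ has a generating set of size $m-1+L$. In particular $L\ge0$. Moreover,
$$L=1+\sum_\sigma(c_\sigma-1).$$

*Proof.* Choose a spanning forest of each $H_\sigma$, and take the ridges corresponding to non-forest edges. Process the pivots in increasing order of the sum of the positions of their vertices.

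When we reach $\sigma$, each ridge containing $\sigma$ and an early vertex is present, because it belongs to an earlier pivot. Let $y$ be a leaf of the forest, with forest edge $yz$. Every ridge around the hinge $\sigma\cup\{y\}$ is present, except possibly $\sigma\cup\{y,z\}$. Add that ridge, remove the leaf, and repeat. This generates all ridges.

The complement in $\operatorname{lk}\sigma$ of the late induced subcomplex deformation retracts onto the early one. So the regions of $H_\sigma$ are the late triangles and $c_\sigma$ further regions. The circuit rank of a plane graph is its number of regions minus one. Summing over $\sigma$ gives the formula. ∎

We will average over vertex orders, as Bagchi and Datta [BD] do for their $\mu$-vector. The inequality needed is essentially known [BDSS, M]. We include a short proof.

**Lemma 3.** Let $\Lambda$ be a triangulated 2-sphere with $k$ vertices. Let $U$ contain each vertex independently with probability $t\in(0,1)$. Put $f(\Lambda)=\mathbb E\,c(\Lambda[U])-1$, where $c$ counts components. Then
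$$f(\Lambda)\le\big((k-3)t-1\big)(1-t)^3.$$
The inequality is strict if $k>4$ and $\Lambda$ is prime.

*Proof.* We use induction on $k$. For $k=4$, both sides equal $-(1-t)^4$.

If $\Lambda=\Lambda_1\#\Lambda_2$, then $f(\Lambda)=f(\Lambda_1)+f(\Lambda_2)+(1-t)^3$. The right side of the inequality obeys the same rule.

Otherwise $\Lambda$ has a vertex $v$ of degree $r\in\{4,5\}$, and the link of $v$ has no chords. For a neighbour $a$ of $v$, form $\Lambda_a$ by deleting $v$ and triangulating the hole with diagonals from $a$. Let $S$ be the set of neighbours of $v$ in $U$, and put
$$D_a=c(\Lambda[U])-c(\Lambda_a[U\setminus v]).$$
There are three cases.

- If $S$ is empty, then $D_a=\mathbf 1_{v\in U}$.
- If $S$ is nonempty and lies in one component of $\Lambda[U\setminus v]$, then $D_a=0$.
- Otherwise $S$ consists of two arcs in different components, and $D_a=\mathbf 1_{a\in S}-\mathbf 1_{v\in U}$. Averaging over a uniform $a$ and over the state of $v$ gives $|S|/r-t$.

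For $r=4$ we obtain
$$\mathbb ED_a\le t(1-t)^4+t^2(1-t)^2(1-2t)_+<t(1-t)^3.$$
For $r=5$ we obtain
$$\mathbb ED_a\le t(1-t)^5+t^2(1-t)^3\Big[(2-5t)_++\frac{t(3-5t)_+}{1-t}\Big].$$
The bracket is at most $2-2t$ for $t\le2/5$, and less than 1 for $t>2/5$. It is therefore less than $2-t$, which again gives $\mathbb ED_a<t(1-t)^3$. Apply the induction hypothesis to the $\Lambda_a$. ∎

**Proposition 4.** Let $M$ have $g$ pivots. For a uniformly random vertex order,
$$0\le\mathbb EL\le1+\frac{d-2}{2d+4}\,m-\frac{2d}{d+2}\,\frac{g}{\binom{d+1}3}.\tag{1}$$
For 3-manifolds and homology 4-spheres, the right side equals $x/10$.

*Proof.* Order the vertices by independent uniform times in $[0,1]$. Given the largest time $t$ in $\sigma$, the vertices of its link are early independently with probability $t$. Since $t$ has density $(d-2)t^{d-3}$,
$$\mathbb E(1-t)^3=\binom{d+1}3^{-1},\qquad \mathbb E\,t(1-t)^3=\frac{d-2}{d+2}\binom{d+1}3^{-1}.$$
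A link with $k_\sigma$ vertices has $2k_\sigma-4$ triangles, so
$$\sum_\sigma(k_\sigma-3)=\tfrac12\tbinom{d+1}3m-g.$$
Lemmas 2 and 3 now give (1). For $d=3$ substitute $g=n$. For $d=4$ substitute $g=E=(m+6n-12)/2$. ∎

Lemma 1 and Proposition 4 prove the first bound of Theorem B(1).

For $d\in\{3,4\}$, let $B(n,x)$ be the number of types of homology $d$-spheres with $n$ vertices and excess $x$. We have also shown that $x\ge0$ and
$$B(n,x)\le C^m m^{x/10}.\tag{2}$$
This proves Theorem B(3).

## 4. The exponent 1/10 is exact

We construct 3-manifolds with the following properties:

- the fundamental group is free, of rank $b$;
- $m=3n+10(b-1)$;
- there are two disjoint families $\mathcal P,\mathcal Q$ of facets, each partitioning the vertex set.

Start with the boundary of the union of the simplices $12345$, $23456$, $34567$, $45678$. Here $n=8$, $m=14$ and $b=0$. Take $\mathcal P=\{1234,5678\}$ and $\mathcal Q=\{1235,4678\}$.

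Given such a manifold, write $\mathcal P=\{F_1,\dots,F_k\}$, where $k=n/4$, and delete these facets. Take one copy of the result for each $z\in\{0,1\}^k$. Whenever two indices differ only in coordinate $i$, identify their copies of $\partial F_i$.

The result is simplicial. Indeed, the vertices of a face meeting two different $F_i$ determine $z$. The vertices of a face inside one $F_i$ determine $z$ up to the identification just made. Every vertex link is a connected sum of two 2-spheres, so the result is a manifold.

The facets of $\mathcal Q$ in the even copies partition the new vertex set, and so do those in the odd copies. By van Kampen's theorem the fundamental group is again free. The new parameters are
$$n'=2^k\,\frac n2,\qquad m'=2^k\Big(m-\frac n4\Big),\qquad b'-1=2^k\Big(b-1+\frac n8\Big).$$
All three properties persist. Under iteration $m/n\to\infty$, so $(b-1)/m\to1/10$.

Fix one of these manifolds with $b\ge2$. Its fundamental group has at least $(N!)^{b-1}$ subgroups of index $N$: let the first generator act as a fixed $N$-cycle and the others arbitrarily. Each subgroup gives a pointed cover with $Nm$ tetrahedra.

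One abstract complex arises from at most $Nn^{nN}$ pointed covers, because a covering map is determined by its values on vertices. Hence
$$T_3(Nm)\ge N^{(b-1-o(1))N}.$$
Since $T_3$ is monotone, this proves Theorem B(2). ∎

## 5. Spheres of small excess

The sharp threshold requires the exact exponential factor when $x$ is small.

**Proposition 5.** For $d\in\{3,4\}$, uniformly in $0\le x\le n/\sqrt{\log n}$,
$$B(n,x)\le\gamma_d^{\,n}\,e^{o(n)}\,n^{x/10}.$$

*Proof.* **Step 1: splitting vertices.** We use an operation of Swartz [S]. Suppose that $X$ is a non-face of $M$ with $d$ vertices, and that $\partial X\subset\operatorname{lk}v$. By (F3), $\operatorname{lk}v=\Lambda_1\#\Lambda_2$ along $X$. A *split* replaces the star of $v$ by
$$(v_1*\Lambda_1)\cup(v_2*\Lambda_2).$$
This is a homology ball with the same boundary as the star, and its interior faces are new. So the result is a homology sphere.

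A split adds one vertex and two facets, and so lowers the excess by $d-2$. Excess is nonnegative. After at most $x$ splits we therefore reach a sphere $M'$ that admits none.

**Step 2: each $M'$ comes from at most $e^{o(n)}$ spheres $M$.** In the gluing data, a split cuts $d$ gluings and inserts two facets. These are glued to each other along $X$, their *base*, and to the $2d$ freed slots. To undo the split, delete the two facets and compose the gluings through them.

In $M'$, mark the base slot of every inserted facet. Record at each slot the number of times it was cut. This places $O(x)$ tokens on $O(n)$ slots, so it has $e^{o(n)}$ outcomes.

To decode, find two marked facets glued along their bases whose counters are all zero. The last split not yet undone provides such a pair. Any such pair comes from a single split whose gluings no remaining split has cut. As an operation on gluing data, that split commutes with all later ones. Undo it, decrease the $2d$ neighbouring counters, and repeat. This recovers $M$.

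**Step 3: the prime summands of $M'$ are small.** Let $P$ be a prime summand of $M'$ that is not a simplex boundary. We claim that
$$n(P)\le C\,x(P).\tag{3}$$

First, every vertex link of $P$ is prime. Suppose that $X$ is a missing facet of $\operatorname{lk}_Pv$. Since $M'$ admits no split, $X$ is a face of $M'$. All its vertices lie in $P$, so it is a face of $P$. Then $X\cup\{v\}$ is a missing facet of $P$, a contradiction.

Second, no link $\operatorname{lk}_Pv$ is a simplex boundary $\partial Z$. Otherwise $Z$ would be a facet, and $P$ would equal $\partial(Z\cup\{v\})$.

Let $d=3$. Write $\delta(\Lambda)$ for the gap in Lemma 3, integrated over $t\in(0,1)$. The proof of Proposition 4 gives
$$\sum_v\delta(\operatorname{lk}_Pv)=x(P)/10-\mathbb EL\le x(P)/10,$$
and every term of the sum is positive. We may assume $x(P)\le n(P)$. By (F2) the average degree is then below 10, so at least half the vertices have degree below 20. Their links have finitely many types, on which $\delta$ has a positive minimum. This proves (3) for $d=3$.

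It follows that a prime homology 3-sphere other than a simplex boundary has excess at least 1. Indeed, with excess 0 it would admit no split, and (3) would apply to it.

Let $d=4$. Every vertex link of $P$ then has excess at least 1. By (F2), with all parameters referring to $P$,
$$n\le\sum_vx(\operatorname{lk}_Pv)=5m-6E+10n=2x.$$
This proves (3) for $d=4$.

**Step 4: counting $M'$.** Call the summands in Step 3 *special*. By (3) and additivity of excess, there are at most $x$ of them, with at most $Cx$ facets in total. By (2), the number of possible lists of special summands, each rooted at an ordered facet, is at most
$$C^x(Cx)^{x/10}\le e^{o(n)}n^{x/10}.$$

Root $M'$ at an ordered facet and explore its tree of summands depth first. Write $1$ or $*$ for the first summand, according as it is a simplex boundary or special. For each non-root facet of each summand, in a canonical order, write:

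- $0$ if nothing is attached there;
- $1$ if a simplex boundary is attached;
- $*$ if the next special summand is attached.

The word and the list determine $M'$. The word has at most $n+x$ ones, at most $x$ stars, and length at most $(d+1)n+o(n)$. The number of such words is at most
$$\binom{(d+1)n}{n}e^{o(n)}=\gamma_d^{\,n}e^{o(n)}.\qquad∎$$

## 6. Proof of Theorem A(2)

Let $A(n,m)$ count spanning spheres with $m$ facets, and put $p=(1-\varepsilon)p_d$. We claim that
$$\sum_mA(n,m)\,p^m\to0.\tag{4}$$

For $d=2$ we have $m=2n-4$, and Tutte [T] showed that there are $\gamma_2^{\,n+o(n)}$ types. This gives (4).

For $d=3,4$ we use $A(n,m)\le n!\,B(n,x)$ and $m=dn+x-O(1)$. If $x\le n/\sqrt{\log n}$, Proposition 5 bounds the corresponding term by
$$(1-\varepsilon)^{dn}e^{o(n)}(n^{1/10}p)^x\le(1-\varepsilon)^{dn}e^{o(n)}.$$
If $x>n/\sqrt{\log n}$, then (2) and $m\le n^2$ bound it, for large $n$, by
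$$C^{n+x}\,n^{x/5-x/d+O(1)}\le n^{-x/30}.$$
Summing proves (4). So with probability tending to 1, $Y_d(n,p)$ has no spanning sphere.

A sum of $m$ weights is at most $w$ with probability at most $w^m/m!\le(ew/m)^m$. Take $w=(1-2\varepsilon)dnp_d/e$. Since $m\ge dn-O(1)$, we have $ew/m\le p$ for large $n$. Thus (4) also gives $W_{n,d}>w$ with probability tending to 1. As $\varepsilon$ is arbitrary, this completes the proof. ∎

## 7. Proof of Theorem A(1)

We apply the second moment method to chains of large blocks of bounded size. Call a sphere *admissible* if $d=2$, or if $d\ge3$ and it is stacked.

**Lemma 6.** Let $J$ be a nonempty proper subset of the facets of an admissible sphere, covering $w$ vertices. Then $|J|\le d(w-d-1)+1$.

*Proof.* For $d=2$, the edges of $J$ form a simple plane graph with at least $|J|+1$ regions. Such a graph has at most $2w-4$ regions.

For $d\ge3$, choose a facet $F_0\notin J$. The other facets arise from a second copy of $F_0$ by repeatedly subdividing a facet at a new vertex. We induct on the number of subdivisions. With none, the claim is clear.

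Suppose the last subdivision put $u$ in $F$, and undo it. If $J$ has $i\ge1$ facets containing $u$, replace them by $F$. For $i=1$, this preserves $|J|$ and does not increase $w$. For $i\ge2$, it lowers $w$ by 1 and $|J|$ by $i-1\le d$. The claim follows. ∎

### Blocks and chains

A *$k$-block* is an admissible sphere on $\{1,\dots,k+d+1\}$ whose first $d+1$ vertices and last $d+1$ vertices form disjoint facets. We call these the *entry* and the *exit*. A block has $dk$ other facets.

There is a family $\mathcal B_k$ of $\gamma_d^{\,k-o(k)}$ blocks, no two of which are isomorphic by a map fixing entry and exit pointwise. To see this, start with the admissible spheres on $k$ vertices rooted at an ordered facet, which will be the entry. There are $\gamma_d^{\,k-o(k)}$ of them, by [T] for $d=2$ and by the Fuss–Catalan count of $(d+1)$-ary trees for $d\ge3$. In each, subdivide a non-entry facet $d+1$ times, always choosing one that contains all the new vertices so far. The new vertices form the exit. Undoing these subdivisions recovers the rooted sphere.

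Fix $k$ large in terms of $d$ and $\varepsilon$. For large $n$, write
$$n=d+1+k_1+\dots+k_N,\qquad k_i\in\{k,k+1\}.$$
Choose blocks $B_i\in\mathcal B_{k_i}$. Identify each exit with the next entry, in order, and delete these $N-1$ facets. This gives a sphere on $n$ *positions*. A *chain* consists of the blocks together with a bijection $\pi$ from the positions to $[n]$.

Block $i$ contributes $f_i=dk_i$ facets, or one more if $i\in\{1,N\}$. Unless stated otherwise, implied constants below may depend on $k$.

Put $p=(1+\varepsilon)p_d$. We treat two definitions of a *good* chain together:

- (a) every facet has weight at most $p$;
- (b) for each $i$, the facets of block $i$ have total weight at most $f_ip/e$.

A good chain of type (a) lies in $Y_d(n,p)$. One of type (b) has weight at most $dnp/e$. So it suffices to show that good chains exist with probability tending to 1.

Block $i$ meets its condition with probability $p^{f_i}$ in case (a), and $(f_ip/e)^{f_i}/f_i!$ in case (b). Both are at least $p^{f_i}/(3f_i)$.

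For chains $S,S'$, let $J_i$ be the set of facets contributed by block $i$ of $S'$ whose images are facets of $S$. Ignoring the weights of these shared facets in the conditions for $S'$ gives
$$\frac{\Pr(S,S'\text{ good})}{\Pr(S\text{ good})\Pr(S'\text{ good})}\le\prod_ir_i.$$
Here $r_i=1$ if $J_i$ is empty, $r_i=O(p^{-|J_i|})$ always, and $r_i\le3f_ip^{-f_i}$ if $|J_i|=f_i$.

By Chebyshev's inequality, it is enough to prove that
$$\mathbb E_{S'}\prod_ir_i\le1+o(1)\tag{5}$$
for a uniformly random chain $S'$, uniformly in $S$.

### Bounding the overlaps

Fix $S$. Let $V_i$ be the set of positions covered by $J_i$, with $V_0=\emptyset$. The set $A_i=V_i\cap V_{i-1}$ lies in the entry of block $i$.

The $i$th *record* of $S'$ is empty if $J_i$ is empty. Otherwise it consists of $B_i$, $J_i$ and the values of $\pi$ on $V_i\setminus A_i$. Give an empty record mass 1, and a nonempty record mass
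$$r_i\,|\mathcal B_{k_i}|^{-1}(e/n)^{|V_i\setminus A_i|}.$$
Since $n(n-1)\cdots(n-v+1)\ge(n/e)^v$, the left side of (5) is at most the sum, over all possible record sequences, of the product of their masses.

Fix the earlier records, as well as $B_i$ and $J_i$; the last two have $O(1)$ choices. Split $J_i$ into components, joining facets that share a vertex. Consider a component with $j$ facets and $w$ vertices, of which $a$ lie in $A_i$.

The degrees in $S$ are bounded. So the component has $O(n)$ possible labellings if $a=0$, and $O(1)$ otherwise. Its contribution to the total mass is therefore a factor $O(n^\eta)$, where
$$\eta=\max(a,1)-w+j/d.$$
Lemma 6 gives the following bounds.

- If $a=0$, then $\eta\le-d+1/d$.
- If $a\le d$, then $\eta\le-1+1/d\le-1/2$.
- If $a=d+1$, add the entry to the component. This gives $\eta\le0$ for $i<N$, and $\eta\le1/d$ for $i=N$.
- If $a=d+1$, $i<N$, and the component covers the exit, add both entry and exit. This gives $\eta\le-1/d$, unless $J_i$ consists of all $dk_i$ facets.

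We bound this last exceptional case directly, with constants independent of $k$. The labels of the entry are known. Those of the exit lie within graph distance $O(k)$ of them in $S$. There are $O(k^2)$ such vertices, so the ordered exit has $k^{O(1)}$ choices.

The entry and exit determine the mod 2 boundary of the image of $J_i$. This boundary determines the image up to complementation in $S$. The image and the ordered entry and exit determine $B_i$. They also determine its labelling, since an automorphism fixing a facet pointwise is trivial. The exceptional records thus have total mass at most
$$k^{O(1)}\,p^{-dk_i}\,\gamma_d^{-k_i+o(k)}(e/n)^{k_i}=(1+\varepsilon)^{-dk_i}e^{o(k)}\le\tfrac14,$$
by the choice of $k$.

Call a nonempty record *saturated* if $V_i$ contains the exit, and *unsaturated* otherwise. We have proved these bounds on the total mass of the nonempty $i$th records:

| Previous record | Total mass |
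|---|---|
| empty, or $i=1$ | $O(n^{-d+1/d})$ |
| unsaturated | $O(n^{-1/2})$ |
| saturated, $i<N$ | at most $1/2$ for saturated records, and at most a constant $K\ge1$ for unsaturated ones |
| saturated, $i=N$ | $O(n^{1/d})$ |

A *run* is a maximal interval of nonempty records. Give the saturated state value 1 and the unsaturated state value $1/(10K)$. For large $n$, each step of a run before block $N$ multiplies the value-weighted mass by at most $2/3$.

So runs with a given start and length $\ell$ have total mass $O(n^{-d+1/d}(2/3)^\ell)$, with an extra factor $n^{1/d}$ if they end at $N$. Summing over all starts and lengths gives
$$O(n^{1-d+1/d})+O(n^{-d+2/d})=o(1).$$
The sum over all collections of runs is therefore at most $e^{o(1)}$. This proves (5) and Theorem A(1). ∎

## 8. Higher dimensions

**Proposition 7.** For $d\ge3$ and $\varepsilon>0$, the number of $d$-manifolds with $m$ facets and vertices in $[n]$ is at most $C_{d,\varepsilon}^m\,n^{d+1+(3/d+\varepsilon)m}$.

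*Proof.* Call a hinge *short* if it lies in at most $K$ facets, and *long* otherwise. Call a facet *bad* if it contains a pivot such that all three hinges between the pivot and the facet are long.

A 2-sphere with $f$ triangles has at most $3f/K$ vertices of degree above $K$. By planarity they span at most $6f/K$ triangles. Hence there are at most $6\binom{d+1}3m/K$ bad facets.

Name one facet, and then expose the others as follows. Whenever a facet is exposed, record which of its hinges are short. A *candidate* is the union of two ridges of exposed facets that share a short hinge.

While an untested candidate exists, use one bit to say whether the first one is a facet, and expose it if so. There are $O(K^2m)$ candidates in the whole process. When none is left, take the first ridge lying in exactly one exposed facet. Name the remaining vertex of its other facet, and expose that facet.

When a vertex has to be named, every unexposed facet that is not bad has at most two exposed neighbours. Indeed, among any three of its ridges, two share a short hinge.

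Let $\Phi$ be the sum of $(3-j)_+$ over the unexposed facets that are not bad, where $j$ is the number of exposed neighbours. Then $\Phi\le3m$, and $\Phi$ never increases. If a named facet and all its neighbours are not bad, exposing it lowers $\Phi$ by
$$(3-j)+(d+1-j)\ge d.$$
So at most $3m/d+O(m/K)$ vertices are named after the first facet. Take $K$ large. ∎

A manifold has at most $m+d$ vertices, so Proposition 7 gives the second bound of Theorem B(1).

A spanning sphere has $m\ge n/(d+1)$. Proposition 7, applied with $\varepsilon/4$, therefore gives (4) for $p=n^{-3/d-\varepsilon/2}$. The two first moment arguments of Section 6 now prove Theorem A(3). ∎

## 9. Coloured triangulations

The upper bounds in Theorem B(1) use planarity of the pivot links together with simpliciality. We show that planarity alone does not give a bounded exponent.

Let $H_d(m)$ count the bipartite, $(d+1)$-regular, properly $(d+1)$-edge-coloured multigraphs on $[m]$ in which every 3-coloured component is dual to a 2-sphere. Chapuy and Perarnau [CP] asked for
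$$\beta_d=\limsup_m\frac{\log(H_d(m)/m!)}{m\log m},$$
and proved $1/6\le\beta_d\le(d-2)/6$.

**Theorem C.** For even $d\ge4$, we have $\beta_{d},\beta_{d+1}\ge(d-2)/8$. Hence $\beta_d=\Theta(d)$.

*Proof.* We reverse the contraction of pairs in [BLR]. Given a properly edge-coloured graph $\Gamma$, replace each vertex $u$ by a white and black pair $u^\circ,u^\bullet$. An edge $uv$ of colour $i$ gives edges $u^\circ v^\bullet$ and $v^\circ u^\bullet$ of colour $i$. Each colour absent at $u$ gives an edge $u^\circ u^\bullet$.

Suppose that every three colours span a forest in $\Gamma$. Then every 3-coloured component of the new graph is dual to a sphere, because adding a leaf inserts a dipole.

Let $\Delta=d/2+1$. The vertices of a graph $\Gamma_0$ are the $\Delta$-subsets of the $d+1$ colours. Two subsets are joined in colour $i$ when their intersection is $\{i\}$. This graph is $\Delta$-regular; let $v$ be its number of vertices. In the subgraph on any three colours, adjacent degrees sum to 4. So its components are points, stars and cycles.

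There are $(N!)^{\Delta v/2}$ labelled $N$-fold covers of $\Gamma_0$. A uniform permutation has $O(\log N)$ cycles on average. Hence at least half of these covers satisfy the forest condition after deleting $O(\log N)$ edges. This gives $N^{(\Delta/2-o(1))vN}$ distinct graphs $\Gamma$.

Expand each into pairs, so that $m=2vN$, and relabel the black vertices in all $(vN)!$ ways. Partners are adjacent, so each resulting graph arises at most $(d+1)^{vN}$ times. Dividing by $m!$ gives
$$\beta_d\ge\frac{\Delta/2-1}{2}=\frac{d-2}{8}.$$
Adding a colour unused in $\Gamma$ gives the same bound for $\beta_{d+1}$. ∎

## References

- [B] B. Benedetti, *Discrete Morse theory for manifolds with boundary*, arXiv:1007.3175.
- [BD] B. Bagchi, B. Datta, *On stellated spheres and a tightness criterion for combinatorial manifolds*, European J. Combin. 36 (2014).
- [BDSS] B. Burton, B. Datta, N. Singh, J. Spreer, *Separation index of graphs and stacked 2-spheres*, J. Combin. Theory Ser. A 136 (2015).
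- [BLR] V. Bonzom, L. Lionni, V. Rivasseau, *Colored triangulations of arbitrary dimensions are stuffed Walsh maps*, arXiv:1508.03805.
- [CP] G. Chapuy, G. Perarnau, *On the number of coloured triangulations of d-manifolds*, arXiv:1807.01022.
- [DJ] B. Durhuus, T. Jónsson, *Remarks on the entropy of 3-manifolds*, arXiv:hep-th/9410110.
- [DP] B. Durhuus, M. Pavelka, *Counting triangulated 3-spheres, nuclei, and polyhedra*, arXiv:2611.16518.
- [GHL] A. Georgakopoulos, J. Haslegrave, J. Larsson Danielsson, *Random triangulations of the d-sphere with minimum volume*, arXiv:2409.00235.
- [LP] E. Lubetzky, Y. Peled, *The threshold for stacked triangulations*, arXiv:2112.12780.
- [LT] Z. Luria, R. Tessler, *A sharp threshold for spanning 2-spheres in random 2-complexes*, arXiv:1609.09837.
- [M] S. Murai, *Tight combinatorial manifolds and graded Betti numbers*, Collect. Math. 66 (2015).
- [R] V. Rivasseau, *Spheres are rare*, arXiv:1303.7371.
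- [S] E. Swartz, *Topological finiteness for edge-vertex enumeration*, Adv. Math. 219 (2008).
- [T] W. T. Tutte, *A census of planar triangulations*, Canad. J. Math. 14 (1962).
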